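\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Constrained Willmore minimizers near the square class]{Symmetry breaking for constrained Willmore minimizers near the square conformal class}
\author{Claude}
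\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the tori in $S^3$ of least Willmore energy in every conformal class $\tau=a+ib$ of a full neighborhood of the square class. The minimizer is unique up to M\"obius transformations. For $a\geq0$ and $|\tau|\geq1$ it is $(1,2)$-equivariant precisely when $a\leq a_*(b)=\frac{30}{23}(b-1)+O((b-1)^2)$. In all remaining classes it has no continuous M\"obius symmetry. This disproves the constrained Willmore conjecture and the constrained Willmore Lawson conjecture of Heller and Pedit. We also extend the equivariant candidates of Heller and Ndiaye from $b\sim1$, $b\neq1$ to all $b>0$, and compute their Lagrange multipliers to first order in $a$.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

The Willmore energy of an immersed torus $f$ in the unit sphere $S^3$ is
\[
\W(f)=\int(H^2+1)\,dA=\tfrac12\int|\mathring\II|^2\,dA .
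\]
It is invariant under M\"obius transformations, which in this paper may reverse orientation. Willmore \cite{Wil} conjectured that the least value of $\W$ is $2\pi^2$, the energy of the Clifford torus. Simon \cite{Sim} proved that a minimizer exists, and Li and Yau \cite{LiYau} proved the inequality for a set of conformal classes containing the square one. The conjecture was settled by Marques and Neves \cite{MarNev}. A recent preprint of Ni and Wang \cite{NiWan} treats all codimensions.

Much less is known once the conformal class is prescribed. For $\tau=a+ib$ in the upper half plane put $T_\tau=\C/2\pi(\Z+\tau\Z)$, and let $\omega(a,b)$ be the infimum of $\W$ over smooth conformal immersions $T_\tau\to S^3$. Kuwert and Sch\"atzle \cite{KuwSch} showed that this infimum is attained by a smooth immersion whenever $\omega(a,b)<8\pi$. Let $\Pi=(\Pi^1,\Pi^2)$ assign to an immersion its conformal class $(a,b)$. An immersion is \emph{constrained Willmore} if
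\[
\delta\W=\alpha\,\delta\Pi^1+\beta\,\delta\Pi^2
\]
for some Lagrange multipliers $\alpha,\beta\in\R$, and it is \emph{non-degenerate} if $\delta\Pi$ is onto. It is \emph{equivariant} if a nontrivial one-parameter group of M\"obius transformations preserves it, and $(1,2)$-equivariant if this group is conjugate to $\operatorname{diag}(e^{i\phi},e^{2i\phi})$.

The simplest examples are the homogeneous tori $f^b=(1+b^2)^{-1/2}(e^{ix},be^{iy})$ of class $(0,b)$, with $f^1$ the Clifford torus. Their stability was analyzed by Kuwert and Lorenz \cite{KuwLor}. Ndiaye and Sch\"atzle \cite{NdiSch} proved that they are the minimizers for $b\sim1$. For each fixed $b\sim1$, $b\neq1$, the main theorem of Heller and Ndiaye \cite{HelNdi2} deforms $f^b$ through $(1,2)$-equivariant constrained Willmore tori of class $(a,b)$, and shows that their multiplier $\alpha$ increases to a positive limit as $a\searrow0$. In \cite{HelNdi1} the same authors prove that these tori minimize for $a$ below an unspecified $a^b>0$. These results do not cover a neighborhood of the square class. In particular they do not reach the non-square classes with $b=1$ or $|\tau|=1$.

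Heller and Pedit \cite{HelPed} conjectured that the minimizer is $(1,2)$-equivariant in every conformal class (the \emph{constrained Willmore conjecture}). They also conjectured that every embedded constrained Willmore torus is equivariant (the \emph{constrained Willmore Lawson conjecture}). The problem has since been explored numerically in \cite{Sol}. No priority is claimed here over what may be observed in such experiments.

This paper solves the problem near the square class. Up to orientation, each class close to the square one is represented in
\[
\mathcal D_\varepsilon=\{\tau=a+ib\;:\;a\geq0,\ |\tau|\geq1,\ |\tau-i|<\varepsilon\}.
\]
The tori will be written as graphs of functions $t\colon T^2=\R^2/2\pi\Z^2\to(-1,1)$,
\begin{equation}\label{graph}
f_t(x,y)=\Big(\sqrt{\tfrac{1-t}{2}}\,e^{ix},\ \sqrt{\tfrac{1+t}{2}}\,e^{iy}\Big)\in S^3\subset\C^2 .
\end{equation}

\begin{The}[Main Theorem]\label{main}
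There are $\varepsilon>0$ and a real analytic function
\[
a_*(b)=\tfrac{30}{23}(b-1)+O\big((b-1)^2\big)
\]
with the following properties. For every $\tau=a+ib\in\mathcal D_\varepsilon$ the constrained Willmore minimizer of class $\tau$ is embedded, and it is unique up to M\"obius transformations and reparametrization.
\begin{enumerate}[(i)]
\item If $a\leq a_*(b)$, it is the $(1,2)$-equivariant torus $f_{(a,b)}$ of Theorem \ref{allb}.
\item If $a>a_*(b)$, it is not equivariant. It is invariant under a dihedral group of order six, and it is the graph of
\[
t=2\sqrt{I_1}\cos(x+2y)+2\sqrt{I_2}\cos(2x+y)+O(|\tau-i|),
\]
where $I_1,I_2>0$ and $I_{1,2}=\frac5{12}\big(a\pm\frac{30}{23}(b-1)\big)+O(|\tau-i|^2)$.
\item With $(\,\cdot\,)_+$ denoting the positive part,
\begin{align*}
\frac{\omega(a,b)}{\pi^2}={}&2+10a+(b-1)^2-22a(b-1)-\tfrac{39}{5}a^2\\
&-\tfrac{23}{5}\Big(a-\tfrac{30}{23}(b-1)\Big)_+^2+O(|\tau-i|^3).
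\end{align*}
\end{enumerate}
\end{The}

Case (ii) contains every $\tau\neq i$ in $\mathcal D_\varepsilon$ with $b=1$ or $|\tau|=1$. Since minimizers are constrained Willmore, we obtain:

\begin{Cor}
The constrained Willmore conjecture and the constrained Willmore Lawson conjecture are false. Both fail on an open set of conformal classes whose closure contains the square class.
\end{Cor}

The second result removes the restriction on $b$ from the main theorem of \cite{HelNdi2} and makes its constants explicit.

\begin{The}\label{allb}
For every $b>0$ and all small $a\geq0$, locally uniformly in $b$, there is an embedded $(1,2)$-equivariant constrained Willmore torus $f_{(a,b)}$ of class $(a,b)$ such that:
\begin{itemize}
\item $f_{(a,b)}$ is real analytic in $(\sqrt a,b)$, it equals $f^b$ for $a=0$, and it is non-degenerate for $a>0$;
\item the normal component of $\partial_{\sqrt a}f_{(a,b)}|_{a=0}$ is $\sqrt{\frac{4+b^2}{3+3b^2}}\,\cos(x+2y)$;
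\item the multipliers are real analytic in $(a,b)$ up to $a=0$, with $\beta_{(a,b)}=\pi^2(1-b^{-2})+O(a)$ and
\[
\frac{\alpha_{(a,b)}}{\pi^2}=\frac{4b^2+6}{b^3}-\frac{2b^6+27b^4+76b^2-27}{b^5(4+b^2)}\,a+O(a^2).
\]
\end{itemize}
In particular, $\alpha_{(a,b)}\nearrow2\pi^2(2b^2+3)/b^3$ as $a\searrow0$ for every $b\geq1$.
\end{The}

\begin{Rem}
By Theorem \ref{main}, the optimal value of the constant $a^b$ of \cite{HelNdi1} is $a_*(b)$ for $b>1$ close to $1$, and it tends to zero with $b-1$. The number $\varepsilon$ is not explicit, and Theorem \ref{allb} does not assert minimality for $b$ far from $1$.
\end{Rem}

The mechanism behind the Main Theorem is an interaction of two Fourier modes. Heller and Ndiaye \cite{HelNdi1,HelNdi2} found that the Clifford torus loses stability for $\W-\alpha\Pi^1$ at $\alpha=10\pi^2$, in the modes $x+2y$ and $2x+y$ simultaneously. They take $b\neq1$ in order to separate these modes. We keep both. To leading order, prescribing $a$ fixes the sum of their squared amplitudes. As a function of the difference, the energy then has a linear term proportional to $b-1$, which favors a single mode, and a quadratic term. The coefficient of the quadratic term turns out to be positive, so mixing the modes lowers the energy when $b-1$ is small compared with $a$.

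The scheme of a local classification followed by a global to local argument is taken from \cite{NdiSch,HelNdi1}. To control the multipliers at the degenerate Clifford torus we use a second order condition from the theory of abnormal extremals \cite{Aru}, together with a blow-up argument.

Section \ref{prelim} sets up notation, and Section \ref{equiv} proves Theorem \ref{allb}. The Main Theorem is proved in Section \ref{minimizers} in four steps:
\begin{enumerate}
\item reduction of the Euler--Lagrange equation to the two critical modes;
\item solution of the reduced minimization problem;
\item smooth convergence of minimizers to the Clifford torus;
\item identification of the minimizers.
\end{enumerate}
The fourth order expansion on which the proof rests is computed in Appendix \ref{app}.

\section{Preliminaries}\label{prelim}

We write $\av{\,\cdot\,}$ for the mean value over a flat torus. Gradients of functionals refer to the inner product $\av{\varphi\psi}$. The Fourier mode $e^{i(kx+ly)}$ is labeled by $\zeta=k+il$, and $n=|\zeta|^2$.

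\subsection{Graphs over the Clifford torus}
In the coordinates $(x,y,t)$ of \eqref{graph} the round metric is
\begin{equation}\label{round}
g_{S^3}=\tfrac12\Big((1-t)\,dx^2+(1+t)\,dy^2+\frac{dt^2}{2(1-t^2)}\Big),
\end{equation}
with volume form $\frac14dx\,dy\,dt$. The area form of $f_t$ is $\frac12J\,dx\,dy$, where
\begin{equation}\label{J}
J^2=1-t^2+\frac{t_x^2}{2(1-t)}+\frac{t_y^2}{2(1+t)} .
\end{equation}
By the first variation of area, the mean curvature $H$ is, up to sign, the gradient of $t\mapsto\av J$. We normalize the energy as
\begin{equation}\label{w}
w(t):=\frac{\W(f_t)}{2\pi^2}=\av{(1+H^2)J}.
\end{equation}

\subsection{The conformal class}\label{confclass}
Consider a metric on $T_\tau$ whose conformal structure is close to that of the coordinate $z=x+iy$. Its Beltrami coefficient is
\begin{equation}\label{mu}
\mu=\frac{g_{11}-g_{22}+2ig_{12}}{g_{11}+g_{22}+2\sqrt{\det g}} .
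\end{equation}
Let $S=\partial_z\partial_{\bar z}^{-1}$ be the Fourier multiplier with symbol $S_\zeta=\bar\zeta/\zeta$, $S_0=0$. It is symmetric for the bilinear pairing $\av{\varphi\psi}$, and it has norm one on each Sobolev space $H^j$. If $v$ solves $v=S(\mu(1+v))$, then $(1+v)(dz+\mu\,d\bar z)$ is a closed form, hence holomorphic for $g$. It is cohomologous to $dz+m\,d\bar z$, where
\begin{equation}\label{m}
m=\av{\mu(1+v)}=\av\mu+\av{\mu S\mu}+\av{\mu S(\mu S\mu)}+\cdots .
\end{equation}
So $g$ has conformal class $(\tau+m\bar\tau)/(1+m)$, and $m$ is a local coordinate on Teichm\"uller space centered at $\tau$. Differentiating \eqref{m} gives $\delta m=\av{(1+v)^2\delta\mu}$.

For graphs we use this coordinate on $T^2=T_i$, and write $m(t)=\rho+i\sigma$. If $f_t$ has class $\tau=a+ib$, then
\begin{equation}\label{rhosigma}
\rho=\frac{1-|\tau|^2}{a^2+(1+b)^2},\qquad\sigma=\frac{2a}{a^2+(1+b)^2}.
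\end{equation}
The torus $f_t$ is constrained Willmore exactly when $t$ is a critical point of
\[
\F_{\lambda,\nu}=w-\lambda\Im m-\nu\Re m
\]
for some $\lambda,\nu\in\R$. At $\tau=i$ the multipliers are related by $(\alpha,\beta)=\pi^2(\lambda,-\nu)$.

The gradient $\nabla\F_{\lambda,\nu}$ is a real analytic map from a neighborhood of $0\in H^6$ to $H^2$. Here $\nabla w$ is a quasilinear elliptic operator of order four, while $\nabla m$ loses only two derivatives. Hence small critical points are smooth.

Constant functions $t$ are the homogeneous tori. For them $m=\rho$ is real and $w=w_0(\rho):=(1+\rho^2)/(1-\rho^2)$. Their gradients $\nabla w$ and $\nabla m$ are constant by symmetry, so $\nabla\Im m=0$. Thus they are critical for every $\lambda$ and a suitable $\nu$.

\subsection{A slice for the M\"obius group}
The group $T^2$ acts isometrically on $S^3$ by translating $(x,y)$. Split the Lie algebra of the M\"obius group as $\mathfrak t\oplus\mathfrak p$, where $\mathfrak t$ is the Lie algebra of $T^2$. A conformal vector field $X$ changes the function $t$ infinitesimally by $X\cdot t=X^t-X^xt_x-X^yt_y$, evaluated along the graph. At $t=0$ this maps $\mathfrak p$ isomorphically onto the eight-dimensional space $\M$ spanned by the modes with $n\in\{1,2\}$. Let $P_\M$ be the orthogonal projection onto $\M$.

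\begin{Lem}\label{slice}
\begin{enumerate}[(a)]
\item If $t_k\to0$ smoothly, then for large $k$ the graph of $t_k$ is M\"obius equivalent to the graph of some $\tilde t_k\in\M^\perp$, with $\tilde t_k\to0$ smoothly.
\item If $t\in\M^\perp$ is small and $\nabla\F_{\lambda,\nu}(t)\in\M$, then $\nabla\F_{\lambda,\nu}(t)=0$.
\item If $t\in\M^\perp$ is small and $X\cdot t=0$, then $X\in\mathfrak t$.
\end{enumerate}
\end{Lem}

\begin{proof}
For small $t$ the map $\mathfrak p\to\M$, $X\mapsto P_\M(X\cdot t)$, is an isomorphism. Part (a) follows by the implicit function theorem. Part (b) follows because $\nabla\F_{\lambda,\nu}(t)$ is orthogonal to every $X\cdot t$, by M\"obius invariance. Part (c) follows because $\mathfrak t$ preserves $\M^\perp$.
\end{proof}

\section{$(1,2)$-Equivariant constrained Willmore tori}\label{equiv}

\subsection{The orbit space}
Graphs of functions of $\xi=x+2y$ are invariant under $\operatorname{diag}(e^{2i\phi},e^{-i\phi})$, so they are $(1,2)$-equivariant. The orbits have length $2\pi/p$, where $p=\sqrt{2/(5-3t)}\in(\frac12,1)$. With $\Gamma(p)=(1-p^2)(4p^2-1)$, formula \eqref{round} becomes
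\[
p^2g_{S^3}=g_B+\vartheta^2,\qquad g_B=\frac{dp^2}{\Gamma}+\frac\Gamma9\,d\xi^2,\qquad\vartheta=dy-\tfrac23(1-p^2)\,d\xi .
\]
The metric $g_B$ has Gauss curvature $K=-\Gamma_{pp}/2=24p^2-5$. Moreover $\operatorname{Hess}p=\frac12\Gamma_p\,g_B$ and $d\vartheta=4p\,\mathrm{vol}_B$.

Consider a closed profile curve which is a graph over $\xi\in\R/2\pi\Z$. Let $s$ be its $g_B$-arclength, $L$ its length and $\kappa$ its geodesic curvature, and put $\A=\int\frac23(1-p^2)\,d\xi$. With respect to $p^2g_{S^3}$, the second fundamental form of the torus over this curve has diagonal entries $\pm\kappa$, $0$ and off-diagonal entry $\pm2p$. The holomorphic form $-\vartheta+i\,ds$ has periods $\A+iL$ and $2(\A+iL)-2\pi$ on the $x$- and $y$-cycles. Therefore (compare \cite{Hel})
\begin{equation}\label{Wtau}
\W=\frac\pi2\int(\kappa^2+16p^2)\,ds,\qquad\A+iL=\frac{2\pi}{2-\tau}.
\end{equation}

The Ansatz of \cite{HelNdi2} amounts to asking that $\kappa$ be an affine function of $p$. In the present coordinates it can be integrated and verified directly.

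\begin{Pro}\label{quadratic}
Let $Z=Ap^2+Bp+C$ and $P=\Gamma-Z^2$. Suppose that a closed profile curve as above satisfies $Z>0$ and
\begin{equation}\label{ode}
(p')^2=P,\qquad p''=\tfrac12P_p,\qquad\xi'=3Z/\Gamma .
\end{equation}
Then the corresponding torus is constrained Willmore, with
\begin{equation}\label{mult}
\alpha-i\beta=\frac{\pi^2\Lambda}{(2-\tau)^2},\qquad\Lambda=5A-8C-i(4AC-B^2+10).
\end{equation}
\end{Pro}

\begin{proof}
The curve has unit speed and unit normal $\vec n=Z\partial_p-(3p'/\Gamma)\partial_\xi$. Let its acceleration be $-\kappa\vec n$. Then $p''=\frac12\Gamma_p-\kappa Z$, so $\kappa=2Ap+B$ by \eqref{ode}. For a variation $\varphi\vec n$ we have $\delta L=\int\kappa\varphi\,ds$, $\delta\A=-4\int p\varphi\,ds$ and
\[
\delta\!\int(\kappa^2+16p^2)\,ds=\int\big(-2\kappa''-\kappa^3-2K\kappa+32pZ+16p^2\kappa\big)\varphi\,ds .
\]
Now use $\kappa''=2A(5p-8p^3-\kappa Z)$, $4AZ-\kappa^2=4AC-B^2$ and $Z-p\kappa=C-Ap^2$. The bracket becomes $(4AC-B^2+10)\kappa-4(5A-8C)p$. Hence
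\[
\delta\W=\tfrac\pi2\Re\big(\Lambda\,\delta(\A+iL)\big)=\pi^2\Re\big(\Lambda(2-\tau)^{-2}\delta\tau\big)
\]
for equivariant variations. The gradient of $\W-\alpha\Pi^1-\beta\Pi^2$ at an equivariant torus is itself equivariant, so it vanishes.
\end{proof}

\subsection{Closing the profile curves}
Fix $b>0$ and put $N=4+b^2$. The torus $f^b$ lies over $p=p_b$, where $p_b^2=(1+b^2)/N$. With $\eta=p-p_b$ define
\[
Z_b=\frac{3b}N+\kappa_b\eta+A_b\eta^2,\qquad\kappa_b=\frac{(4-b^2)p_b}{b},\qquad A_b=\frac{8+6b^2}{b^3}.
\]
Its other coefficients are $B_b=-N^2p_b/b^3$ and $C_b=(b^4+2b^2+2)/b^3$. Expanding at $p_b$ gives
\begin{equation}\label{R}
\Gamma-Z_b^2=-\eta^2R,\qquad R=\frac{N^2}{b^2}\Big(1+\frac{4p_b}{b^2}\,\eta+\frac{4Np_b^2}{b^4}\,\eta^2\Big).
\end{equation}
For $Z$ near $Z_b$, a small fixed circle around $p_b$ in the complex plane encloses exactly two roots of $P$. Integration over this circle defines real analytic functions of $(A,B,C)$,
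\[
\Theta=\oint\frac{3Z}{\Gamma}\frac{dp}{\sqrt P},\qquad\A=\oint\frac{2Z}{4p^2-1}\frac{dp}{\sqrt P},\qquad L=\oint\frac{dp}{\sqrt P},
\]
where the branch is chosen so that $L>0$. If the two roots are real and distinct, these are the increments of $\xi$, $\A$ and $s$ over one period of the solution $p$ of \eqref{ode}. At $Z_b$ the residue theorem gives $\Theta=2\pi$ and $\A+iL=2\pi(2+ib)/N=2\pi/(2-ib)$.

\begin{Lem}\label{closing}
For $\tau=a+ib$ near the positive imaginary axis, the equations $\Theta=2\pi$ and $\A+iL=2\pi/(2-\tau)$ have a solution $Z_{(a,b)}$ which is real analytic in $(a,b)$, with $Z_{(0,b)}=Z_b$. Moreover $\partial_aZ_{(a,b)}|_{a=0}=d_0+d_1\eta+d_2\eta^2$, where
\[
d_0=-\frac N{2b},\qquad d_1=\frac{1-2b^2}{b^3p_b},\qquad d_2=\frac{3(3-b^2N)}{b^5}.
\]
\end{Lem}

\begin{proof}
Differentiation under the integral gives
\[
(\delta\Theta,\delta\A,\delta L)=\oint\big(3,\ 2(1-p^2),\ Z\big)\,\frac{\delta Z\,dp}{P^{3/2}} .
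\]
At $Z_b$, the integral $\oint gP^{-3/2}dp$ equals $-2\pi$ times the coefficient of $\eta^2$ in $gR^{-3/2}$. Write $\delta Z\,R^{-3/2}=h_0+h_1\eta+h_2\eta^2+O(\eta^3)$. Then $\delta\Theta=-6\pi h_2$, and when $h_2=0$,
\[
\delta\A=4\pi(h_0+2p_bh_1),\qquad\delta L=-2\pi(A_bh_0+\kappa_bh_1).
\]
Since $\kappa_b-2p_bA_b=B_b\neq0$, the inverse function theorem applies.

For the derivative in $a$ we need $h_2=0$ and $\delta\A+i\,\delta L=2\pi(4-b^2+4ib)/N^2$. The solution is $h_0=-b^2/(2N^2)$, $h_1=1/(p_bN^2)$. Multiplying $h_0+h_1\eta$ by
\[
R^{3/2}=\frac{N^3}{b^3}\Big(1+\frac{6p_b}{b^2}\,\eta+\frac{6(N+1)p_b^2}{b^4}\,\eta^2+O(\eta^3)\Big)
\]
yields $d_0,d_1,d_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{allb}]
The local maximum value of $P=\Gamma-Z_{(a,b)}^2$ near $p_b$ is analytic in $(a,b)$. It vanishes for $a=0$, and there its $a$-derivative is $-2Z_b(p_b)d_0=3$. So for small $a>0$ the polynomial $P$ has two simple real roots near $p_b$. By the Morse lemma the larger one is analytic in $(\sqrt a,b)$, and it equals $p_b+\frac bN\sqrt{3a}+O(a)$.

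Solve \eqref{ode} starting from this root and $\xi=0$. Since $\xi'>0$ and $\Theta=2\pi$, the solution is the graph of a $2\pi$-periodic function
\[
p=p_b+\tfrac bN\sqrt{3a}\,\cos\xi+O(a),
\]
analytic in $(\sqrt a,b,\xi)$. The torus $f_{(a,b)}$ over it is embedded. It has class $(a,b)$ by \eqref{Wtau}, and it is constrained Willmore by Proposition \ref{quadratic}. It is non-degenerate for $a>0$, because there the family is a smooth section of $\Pi$. At $f^b$ we have $dt/dp=4/(3p_b^3)$ and $|\partial_t|=(1+b^2)/(4b)$. The normal variation is therefore $\cos\xi/(\sqrt3\,p_b)$, as claimed.

By \eqref{mult} the multipliers are analytic in $(a,b)$. At $a=0$,
\[
\Lambda=\frac{24+14b^2-8b^4}{b^3}-i\,\frac{20+21b^2-b^4}{b^2}=\Big(\frac{4b^2+6}{b^3}-i\,\frac{b^2-1}{b^2}\Big)(2-ib)^2,
\]
which gives $\alpha_{(0,b)}$ and $\beta_{(0,b)}$. Write $\partial_a\Lambda|_{a=0}=U-iV$. From $C=Z(0)$, $4AC-B^2=4AZ-Z_p^2$ and Lemma \ref{closing},
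\begin{align*}
U&=(5-8p_b^2)d_2+8p_bd_1-8d_0=b^{-5}\Big(\tfrac{27(4-b^2)}{N}-28b^2+9b^4+4b^6\Big),\\
V&=\tfrac{12b}Nd_2+4A_bd_0-2\kappa_bd_1=b^{-4}\Big(\tfrac{108}N-72-82b^2-16b^4\Big).
\end{align*}
Differentiating \eqref{mult} at $a=0$ now gives
\begin{align*}
\frac{\partial_a\alpha}{\pi^2}&=\frac{(4-b^2)U+4bV}{N^2}+\frac{4\alpha+2b\beta}{\pi^2N}\\
&=\frac{27-100b^2-41b^4-4b^6}{b^5N}+\frac{2(b^2+3)}{b^3}
=-\frac{2b^6+27b^4+76b^2-27}{b^5N}.\qedhere
\end{align*}
\end{proof}

\section{The minimizers near the square class}\label{minimizers}

\subsection{Step 1: Reduction to two modes}
By Appendix \ref{app}, the linear term of $m$ at $t=0$ is $-\frac12\av t$, and the quadratic term of $\F_{\lambda,0}$ is $\sum_\zeta Q_\lambda(\zeta)|\hat t_\zeta|^2$, where
\begin{equation}\label{Q}
Q_\lambda(0)=\tfrac12,\qquad Q_\lambda(\zeta)=\frac{n-2}4\Big(n-1-\frac{\lambda kl}{n}\Big)\quad(\zeta\neq0).
\end{equation}
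Put $\zeta_1=1+2i$, $\zeta_2=2+i$, $\xi_1=x+2y$ and $\xi_2=2x+y$. We have $|kl|\leq n/2$, and the only values of $n$ with $2<n<8$ are $4$ and $5$. This gives, on the modes with $n>2$:
\begin{itemize}
\item $Q_\lambda>0$ if $|\lambda|<10$;
\item $Q_{10}\geq0$, with zeros exactly at $\pm\zeta_1$ and $\pm\zeta_2$;
\item $Q_\lambda<0$ on at least four modes if $|\lambda|>10$.
\end{itemize}

Decompose $t\in\M^\perp$ as
\[
t=t_0+2\Re\big(z_1e^{i\xi_1}+z_2e^{i\xi_2}\big)+t^\perp,
\]
where $t_0\in\R$, $z=(z_1,z_2)\in\C^2$, and $t^\perp$ lies in the span $\mathcal R$ of the remaining modes. Consider the equations
\begin{equation}\label{LS}
\nabla\F_{\lambda,\nu}(t)\perp\R\oplus\mathcal R,\qquad\Re m(t)=\rho .
\end{equation}
At $(t,\lambda,\nu)=(0,10,0)$ their linearization in $(t_0,t^\perp,\nu)$ is
\[
(t_0,t^\perp,\nu)\longmapsto\big(t_0+\tfrac\nu2,\ 2Q_{10}t^\perp,\ -\tfrac{t_0}2\big),
\]
an isomorphism from $H^6\times\R$ to $H^2\times\R$ on these modes. So \eqref{LS} has a locally unique solution $(t,\nu)$, which is analytic in $(z,\lambda,\rho)$ near $(0,10,0)$. By uniqueness it is equivariant under $T^2$ and under $(x,y)\mapsto(-x,-y)$, and $t$ is constant when $z=0$.

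Let $\Psi$ be the value of $w-\lambda\Im m$ at this solution. Translations rotate $z_1$ and $z_2$ independently. Hence $\Psi$ is an analytic function of $\lambda$, $\rho$ and $I_j=|z_j|^2$, and it equals $w_0(\rho)$ at $z=0$. Differentiating $\Psi$ and using \eqref{LS} and Lemma \ref{slice}(b), we get
\begin{equation}\label{envelope}
\Im m(t)=-\partial_\lambda\Psi,\qquad\nabla\F_{\lambda,\nu}(t)=0\iff d_z\Psi=0 .
\end{equation}

\begin{Pro}\label{expansion}
We have
\begin{align*}
\Psi={}&w_0(\rho)-\tfrac35(\lambda-10)(I_1+I_2)+\tfrac{72}5\rho\,(I_1-I_2)\\
&-\tfrac{702}{125}(I_1^2+I_2^2)-\tfrac{612}{25}I_1I_2+\cdots,
\end{align*}
where each omitted monomial in $(I_1,I_2,\lambda-10,\rho)$ has degree at least three and contains $I_1$ or $I_2$.
\end{Pro}

This is proved in Appendix \ref{app}.

\subsection{Step 2: The reduced minimization problem}
Write $I_{1,2}=\frac12I(1\pm\theta)$ with $\theta\in[-1,1]$. Then $\Psi=w_0(\rho)+I\,\Xi$ with an analytic function
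\[
\Xi=-\tfrac35(\lambda-10)+\tfrac{72}5\rho\,\theta+\tfrac{414\theta^2-1116}{125}\,I+O\big(I^2+(\lambda-10)^2+\rho^2\big).
\]
By \eqref{envelope}, a critical point with $z\neq0$ and $m=\rho+i\sigma$ satisfies
\begin{equation}\label{radial}
\partial_I(I\,\Xi)=0,\qquad-I\,\partial_\lambda\Xi=\sigma .
\end{equation}
In particular $\sigma>0$. The Jacobian of \eqref{radial} in $(I,\lambda)$ is invertible at $I=\rho=0$, $\lambda=10$, for every $\theta$. So \eqref{radial} has a unique solution near $(0,10)$, analytic in $(\rho,\sigma,\theta)$, and
\begin{equation}\label{Ilambda}
I=\sigma\big(\tfrac53+O(|m|)\big),\qquad\lambda=10+O(|m|).
\end{equation}
For $\sigma>0$ let $t(\rho,\sigma,\theta)$ be the corresponding solution of \eqref{LS} with $z_j=\sqrt{I_j}$. Its conformal class is exactly $m=\rho+i\sigma$. Its normalized energy is $\E=\Psi+\lambda\sigma$, and inserting \eqref{Ilambda} gives
\begin{equation}\label{E}
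\E=1+2\rho^2+10\sigma+24\,\theta\rho\sigma+\tfrac{46\theta^2-124}{5}\,\sigma^2+O(|m|^3),
\end{equation}
uniformly in $\theta$.

\begin{Lem}\label{theta}
There is an analytic function $r(\sigma,\theta)=\frac{23}{30}\theta+O(\sigma)$ such that the following holds for small $\sigma>0$ and small $\rho\leq0$. The function $\E(\rho,\sigma,\cdot)$ has a unique minimum point $\theta_*$ on $[-1,1]$. If $-\rho\geq\sigma r(\sigma,1)$, then $\theta_*=1$. Otherwise $\theta_*\in(-1,1)$ and $r(\sigma,\theta_*)=-\rho/\sigma$. In both cases $t(\rho,\sigma,\theta_*)$ is a smooth constrained Willmore torus.
\end{Lem}

\begin{proof}
Equations \eqref{radial} say that $\Psi+\lambda\sigma$ is stationary in $(I,\lambda)$. Hence $\partial_\theta\E=I\,\partial_\theta\Xi$. As an analytic function of $(\rho,\sigma,\theta)$,
\[
\partial_\theta\Xi=\tfrac{72}5\big(\rho+\tfrac{23}{30}\theta\sigma\big)+O(|m|^2).
\]
This function vanishes at $m=0$ for all $\theta$, and it increases with $\rho$. By the implicit function theorem its zero set has the form $\rho=-\sigma r(\sigma,\theta)$, with $r$ as stated. So $\partial_\theta\E$ has the sign of $\rho+\sigma r(\sigma,\theta)$. This expression is strictly increasing in $\theta$ and negative at $\theta=-1$, which proves the claims about $\theta_*$.

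If $\theta_*=1$, then $z_2=0$ and $\partial_{I_1}\Psi=0$. If $\theta_*<1$, then $\partial_{I_1}\Psi=\partial_{I_2}\Psi=0$. Either way $d_z\Psi=0$, and \eqref{envelope} applies.
\end{proof}

\subsection{Step 3: Smooth convergence of the minimizers}
Let $f\colon T_\tau\to S^3$ be a smooth conformal immersion with metric $g=e^{2u}|dz|^2$ and unit normal $\vec n$. The variation $\cos\varphi\,f+\sin\varphi\,\vec n$ has metric
\[
g-2\varphi\,\II+d\varphi\otimes d\varphi+\varphi^2(\II^2-g)+\cdots .
\]
Let $m_f(\varphi)$ be its coordinate \eqref{m}, centered at $\tau$. By \eqref{mu}, the linear and quadratic terms of its Beltrami coefficient are
\begin{align*}
\mu_1&=-\tfrac12e^{-2u}\varphi\,(\II_{11}-\II_{22}+2i\,\II_{12}),\\
\mu_2&=\tfrac14e^{-2u}(\varphi_x+i\varphi_y)^2+O(|\II|^2\varphi^2).
\end{align*}
For $c\in\C$ let $q=\Re(\bar c\,dz^2)/(4|T_\tau|)$, where $|T_\tau|$ is the flat area. We have $|\av{\mu_1S\mu_1}|\leq\av{|\mu_1|^2}$. So the linear term of $\Re(\bar c\,m_f)$ is $-2\int\varphi\,g(q,\II)\,dA$, and its quadratic term is
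\begin{equation}\label{secondvar}
\int q(\nabla\varphi,\nabla\varphi)\,dA+O\Big(\int|q|\,|\II|^2\varphi^2\,dA\Big).
\end{equation}
The implied constant is universal, and all norms and gradients here refer to $g$.

The next lemma is an instance of Arutyunov's second order condition \cite{Aru}. It does not require $f$ to be non-degenerate. We include the standard proof by penalization.

\begin{Lem}\label{index}
If $f$ minimizes $\W$ in its conformal class, then there is $c\in\C$ such that $f$ is critical for $\W-\Re(\bar c\,m_f)$, and the second variation of this functional has index at most two.
\end{Lem}

\begin{proof}
Let $E\subset C^\infty(T_\tau)$ be a finite-dimensional subspace with a Euclidean norm. Let $\varphi_j$ minimize $\W+j|m_f|^2+|\varphi|^4$ on a small closed ball of $E$. Since $f$ is a constrained minimizer, $\varphi_j\to0$. Put $c_j=-2j\,m_f(\varphi_j)$. For large $j$, the function $\W-\Re(\bar c_jm_f)+|\varphi|^4$ is critical at $\varphi_j$. Its Hessian there is nonnegative on $\ker dm_f(\varphi_j)$, which has codimension at most two.

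Normalize $(1,c_j)$ and pass to a limit. This gives a unit vector $(c_0,c)\in\R_{\geq0}\times\C$ such that $c_0\W-\Re(\bar c\,m_f)$, restricted to $E$, is critical at $0$ with index at most two. The set of such vectors is compact and shrinks as $E$ grows. Hence one vector works for all $E$.

Suppose that $c_0=0$. Then $q\neq0$. As $q$ is trace free, it is positive in some constant direction. Take three functions with disjoint supports which oscillate rapidly in that direction. By \eqref{secondvar}, the second variation is negative definite on their span, a contradiction. So we may divide by $c_0$.
\end{proof}

The corresponding Euler--Lagrange equation is
\begin{equation}\label{EL}
\Delta H+|\mathring\II|^2H=-2\,g(q,\II).
\end{equation}
By Theorem \ref{allb}, $\omega(a,b)\leq2\pi^2+o(1)<8\pi$ on $\mathcal D_\varepsilon$ as $\varepsilon\to0$. So smooth minimizers exist there, by the theorem of Kuwert and Sch\"atzle recalled in the introduction.

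\begin{Pro}\label{compact}
Let $\tau_k\to i$ in $\mathcal D_\varepsilon$, and let $f_k\colon T_{\tau_k}\to S^3$ be smooth minimizers. Identify $T_{\tau_k}$ linearly with $T^2$. After passing to a subsequence and applying M\"obius transformations, $f_k\to f^1$ smoothly, and the multipliers $c_k$ of Lemma \ref{index} converge.
\end{Pro}

\begin{proof}
\emph{Normalization.} Following \cite{LiYau}, apply a M\"obius transformation so that $\av{f_k}=0$. With $\lambda_1$ the first eigenvalue of the flat metric,
\[
2\pi^2+o(1)\geq\W(f_k)\geq\operatorname{Area}(f_k)=\tfrac12\int|df_k|^2\geq\tfrac12\lambda_1(T_{\tau_k})\,|T_{\tau_k}|\longrightarrow2\pi^2 .
\]
Thus $\int H_k^2\,dA\to0$. Moreover, a subsequence converges strongly in $H^1$ to a weakly conformal map into $S^3$ of the form $v_1\cos x+v_2\sin x+v_3\cos y+v_4\sin y$. The vectors $v_j$ are then orthogonal and of equal length. After an isometry of $S^3$ the limit is $f^1$.

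\emph{Blow-up.} We claim that
\[
M_k=\max\big(|\II_k|+|q_k|^{1/2}+e^{-u_k}\big)
\]
is bounded. Suppose instead that $M_k\to\infty$, and dilate $\R^4$ by the factor $M_k$ around the image of a maximum point $o_k$. Equation \eqref{EL} is invariant under this dilation, with the same tensor $q_k$. For the dilated surfaces, $|\II_k|+|q_k|^{1/2}+e^{-u_k}\leq1$, with equality at $o_k$.

These surfaces are locally graphs over discs of fixed size, with uniform $C^{1,1}$ bounds. Equation \eqref{EL} bounds $H_k$ locally in $W^{2,p}$ for all finite $p$. The mean curvature equation then bounds the graphs in $C^{3,\gamma}$. Since $q_k$ is the real part of a bounded holomorphic differential, we can iterate and obtain local bounds on all derivatives. A subsequence therefore converges smoothly, in the pointed sense, to a complete immersed surface $\Sigma$ in $\R^3$. It is minimal because $\int H_k^2\,dA\to0$. It has finite total curvature because $\int|\mathring\II_k|^2dA=2\W(f_k)$ is bounded.

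\emph{The limit is a plane.} Before the dilation, Simon's monotonicity formula \cite{Sim} gives, for every ball $B_r\subset\R^4$,
\[
\frac{\operatorname{Area}(f_k^{-1}B_r)}{r^2}\leq\frac{\W(f_k)}4+\Big(\frac{\operatorname{Area}(f_k^{-1}B_r)}{r^2}\Big)^{1/2}\Big(\int_{f_k^{-1}B_r}(H_k^2+1)\,dA\Big)^{1/2}.
\]
The left side is thus bounded. Hence the last integral tends to zero when $r$ is a fixed multiple of $1/M_k$. So the area of $\Sigma$ in any ball of radius $r$ is at most $\frac{\pi^2}2r^2<2\pi r^2$. For a complete minimal surface of finite total curvature, the ratio of this area to $\pi r^2$ tends to an integer as $r\to\infty$ \cite{JorMee}. This integer must be one, and by monotonicity $\Sigma$ is a plane. In particular $|\II_k|(o_k)\to0$.

\emph{The conformal factor.} On the dilated surfaces $u_k\geq0$. Also $-\Delta_gu_k$ is the Gauss curvature, which tends to zero locally. Suppose that $u_k(o_k)$ stays bounded along a subsequence. By Harnack's inequality, $u_k$ then subconverges to a nonnegative harmonic function on the plane, that is, to a constant. This contradicts the boundedness of $\int e^{-2u_k}dA=|T_{\tau_k}|$. Hence $e^{-u_k(o_k)}\to0$, and so $|q_k|(o_k)\to1$.

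\emph{The multiplier.} By Liouville's theorem, $q_k$ subconverges to a constant trace-free form $q\neq0$ on the plane. The second variation of $\W$ is a local expression, and the error in \eqref{secondvar} tends to zero on compact sets. So for compactly supported $\varphi$, the quadratic term of $\W-\Re(\bar c_km_{f_k})$ converges to
\[
\int_{\R^2}\tfrac14(\Delta\varphi)^2-q(\nabla\varphi,\nabla\varphi).
\]
Choose Euclidean coordinates with $q(\partial_1,\partial_1)>0$. The integral is negative for $\varphi=\chi\sin(\delta x_1)$, if $\delta>0$ is small and $\chi$ is a sufficiently wide cutoff function. Three translates of $\varphi$ with disjoint supports give index at least three for large $k$. This contradicts Lemma \ref{index} and proves the claim.

\emph{Conclusion.} The same local estimates now apply without dilation. The surfaces have bounded geometry and bounded area, hence bounded intrinsic diameter. The functions $u_k$ are bounded below, and $\min u_k$ is bounded above because the areas are bounded. Harnack's inequality and Schauder estimates bound $u_k$ with all its derivatives. So $f_k$ is bounded in $C^\infty(T^2)$. Finally $c_k$ is bounded, since $|q_k|$ is a constant multiple of $|c_k|e^{-2u_k}/|T_{\tau_k}|$.
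\end{proof}

\subsection{Step 4: Identification of the minimizers}
By \eqref{rhosigma}, the classes in $\mathcal D_\varepsilon$ have $\rho\leq0$ and $\sigma\geq0$.

\begin{Pro}\label{identify}
If $\varepsilon$ is small, every minimizer with class in $\mathcal D_\varepsilon$ is M\"obius equivalent, up to reparametrization, to $f^b$ when $\sigma=0$, and to the graph of $t(\rho,\sigma,\theta_*)$ when $\sigma>0$.
\end{Pro}

\begin{proof}
Otherwise there is a sequence of counterexamples $f_k$ with $\tau_k\to i$. By Proposition \ref{compact} and Lemma \ref{slice}(a), we may take them to be graphs of functions $t_k\in\M^\perp$ of class $\tau_k$, with $t_k\to0$ smoothly.

The coordinates $m_{f_k}$ on Teichm\"uller space converge to $m$. So $t_k$ is critical for some $\F_{\lambda_k,\nu_k}$, where $2\pi^2(\nu_k+i\lambda_k)$ has the same limit as $c_k$. Call the limit multipliers $(\lambda,\nu)$. Then $t=0$ is critical for $\F_{\lambda,\nu}$, which forces $\nu=0$. The index bound of Lemma \ref{index} passes to the limit, so \eqref{Q} gives $|\lambda|\leq10$.

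Suppose that $|\lambda|<10$. Then $Q_\lambda$ is invertible on $\M^\perp$. By the implicit function theorem, the equations $\nabla\F_{\lambda_k,\nu}(t)\in\M$ and $\Re m(t)=\rho_k$ have only one small solution $(t,\nu)$ with $t\in\M^\perp$. A constant function is such a solution. So $f_k$ is homogeneous, and is not a counterexample.

Suppose that $\lambda=-10$. The reflection $y\mapsto-y$ replaces $(m,\lambda_k)$ by $(\bar m,-\lambda_k)$. It turns $t_k$ into a solution of \eqref{LS} which is critical and has $\Im m\leq0$. By \eqref{radial} this solution has $z=0$, so $f_k$ is again homogeneous.

It remains to consider $\lambda=10$, where $t_k$ itself solves \eqref{LS}. If $z=0$, then $f_k$ is homogeneous. If $z\neq0$, then $\sigma_k>0$, and by \eqref{radial} the function $t_k$ is a translate of $t(\rho_k,\sigma_k,\theta_k)$ for some $\theta_k\in[-1,1]$. The graph of $t(\rho_k,\sigma_k,\theta_*)$ is a smooth competitor in the same conformal class. Lemma \ref{theta} therefore gives $\theta_k=\theta_*$, a contradiction.
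\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{identify} gives uniqueness and embeddedness. By \eqref{rhosigma},
\[
-\rho-\sigma r(\sigma,1)=\tfrac12(b-1)-\tfrac{23}{60}a+O(|\tau-i|^2).
\]
So the inequality $-\rho\geq\sigma r(\sigma,1)$ is equivalent to $a\leq a_*(b)$, for an analytic function $a_*$ with the stated expansion.

(i) The torus $f_{(a,b)}$ is the graph of a function of $\xi_1$. This function lies in $\M^\perp$ and has $z_2=0$. The multipliers $(\alpha,\beta)$ are close to $(10\pi^2,0)$, so $(\lambda,\nu)$ is close to $(10,0)$. Hence for $a>0$ the function is a translate of $t(\rho,\sigma,1)$, and Lemma \ref{theta} applies.

(ii) Here $|\theta_*|<1$, so $z_1z_2\neq0$. By Lemma \ref{slice}(c), a conformal vector field tangent to the minimizer lies in $\mathfrak t$. It must annihilate both $e^{i\xi_1}$ and $e^{i\xi_2}$, so it is zero.

The translation by $(\frac{2\pi}3,\frac{2\pi}3)$ and the map $(x,y)\mapsto(-x,-y)$ are induced by isometries of $S^3$, and they fix $z\in\R^2$. They therefore preserve the minimizer, and they generate a dihedral group of order six. The formulas for $t$ and $I_{1,2}$ follow from \eqref{Ilambda} and $\sigma\theta_*=-\frac{30}{23}\rho+O(\sigma^2)$.

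(iii) Minimizing \eqref{E} over $\theta\in[-1,1]$ gives
\[
\frac{\omega}{2\pi^2}=1+2\rho^2+10\sigma+24\rho\sigma-\tfrac{78}5\sigma^2-\tfrac{46}5\big(\sigma+\tfrac{30}{23}\rho\big)_+^2+O(|m|^3).
\]
Now substitute $\rho=-\frac12(b-1)+O(|\tau-i|^2)$ and $\sigma=\frac a2-\frac a2(b-1)+O(|\tau-i|^3)$.
\end{proof}

\begin{Rem}
At $(a,b)=(0,1)$, Theorem \ref{allb} gives $\alpha=10\pi^2$, $\partial_b\alpha=-22\pi^2$ and $\partial_a\alpha=-\frac{78}5\pi^2$. Formula \eqref{E} with $\theta=1$ gives the same three numbers. The two computations are independent of each other.
\end{Rem}

\appendix
\section{The penalized Willmore energy to fourth order}\label{app}

In this appendix, a subscript on $J,H,\mu,w,m$ denotes the homogeneous part of that degree in $t$. Put $D=t_x+it_y$. From \eqref{J} we get $J_1=0$ and
\[
J_2=-\tfrac12t^2+\tfrac14|D|^2,\qquad J_3=\tfrac14t\Re D^2,\qquad J_4=-\tfrac18t^4+\tfrac38t^2|D|^2-\tfrac1{32}|D|^4 .
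\]
Since $H_j=\nabla\av{J_{j+1}}$, we have
\[
H_1=-t-\tfrac12\Delta t,\qquad H_2=-\tfrac14\Re D^2-\tfrac12t(t_{xx}-t_{yy}).
\]
By \eqref{w},
\[
w_2=\av{J_2+H_1^2},\quad w_3=\av{J_3+2H_1H_2},\quad w_4=\av{J_4+H_2^2+2H_1H_3+H_1^2J_2}.
\]
Formulas \eqref{round} and \eqref{mu} give
\begin{gather*}
\mu_1=-\tfrac12t,\qquad\mu_2=\tfrac18D^2,\qquad\mu_3=\tfrac18t(|D|^2-t^2),\\
\mu_4=\tfrac5{32}t^2D^2-\tfrac1{32}D^2|D|^2+\tfrac1{16}t^2\Re D^2 .
\end{gather*}
Put $\psi=\mu_2+\mu_1S\mu_1$. Then \eqref{m} and the symmetry of $S$ give $m_1=\av{\mu_1}$, $m_2=\av\psi$ and
\begin{align*}
m_3&=\av{\mu_3+2\mu_2S\mu_1+\mu_1(S\mu_1)^2},\\
m_4&=\av{\mu_4+2\mu_3S\mu_1+\mu_2(S\mu_1)^2+\psi S\psi}.
\end{align*}

\subsection*{Quadratic terms}
On the mode $\zeta$, the operator $t\mapsto H_1$ is multiplication by $\frac n2-1$, and $t\mapsto D$ is multiplication by $i\zeta$. Hence
\begin{equation}\label{order2}
w_2=\sum_\zeta\frac{(n-1)(n-2)}4|\hat t_\zeta|^2,\qquad m_2=\sum_{\zeta\neq0}\Big(\frac{\zeta^2}8+\frac{\bar\zeta^2}{4n}\Big)|\hat t_\zeta|^2 .
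\end{equation}
This proves \eqref{Q}. In particular $Q_{10}(2\zeta_j)=\frac{135}2$ and $Q_{10}(\zeta_1+\zeta_2)=48$.

From now on $t$ is even, so its Fourier coefficients are real. Let
\[
t^{(1)}=2\sqrt{I_1}\cos\xi_1+2\sqrt{I_2}\cos\xi_2 .
\]
We shall use
\[
\zeta_1^2=-3+4i,\quad\zeta_2^2=3+4i,\quad\zeta_1\zeta_2=5i,\quad S_{\zeta_1}=\tfrac{-3-4i}5,\quad S_{\zeta_2}=\tfrac{3-4i}5,
\]
and $S_{\zeta_1\pm\zeta_2}=\mp i$. By \eqref{order2},
\begin{equation}\label{m2}
m_2(t^{(1)})=-\tfrac{21}{20}(I_1-I_2)+\tfrac35\,i\,(I_1+I_2).
\end{equation}

\subsection*{Cubic terms}
We have $\av{J_3}=-\frac18\av{t^2(t_{xx}-t_{yy})}$, and $\av{H_1H_2}$ is the derivative of $\av{J_3}$ in the direction $H_1$. Also $\Im m_3=-\frac18\Im\av{D^2St+t(St)^2}$. Symmetrizing,
\[
w_3-10\Im m_3=\frac1{24}\sum_{\gamma_1+\gamma_2+\gamma_3=0}(K_w-10K_m)\,\hat t_{\gamma_1}\hat t_{\gamma_2}\hat t_{\gamma_3},
\]
where
\[
K_w=\Big(\sum_j\Re\gamma_j^2\Big)\Big(\sum_j|\gamma_j|^2-5\Big),\qquad K_m=\Im\sum_{\mathrm{cyc}}\big(\gamma_1\gamma_2S_{\gamma_3}-S_{\gamma_1}S_{\gamma_2}\big).
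\]
The values we need are
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
(\gamma_1,\gamma_2,\gamma_3)&K_w&K_m&K_w-10K_m\\\hline
(\zeta_1,-\zeta_1,0)&-30&-\frac{24}{25}&-\frac{102}5\\
(\zeta_1,\zeta_1,-2\zeta_1)&-450&-\frac{72}{25}&-\frac{2106}5\\
(\zeta_1,\zeta_2,-\zeta_1-\zeta_2)&0&0&0
\end{array}
\]
The first two rows change sign when $\zeta_1$ is replaced by $\zeta_2$. The mode $\zeta_1-\zeta_2$ belongs to $\M$, so it does not occur on the slice.

\subsection*{Quartic terms}
Here $t=t^{(1)}$, and $[c,c']$ stands for $c(I_1^2+I_2^2)+c'I_1I_2$. We have $D=-2\sqrt{I_1}\,\zeta_1\sin\xi_1-2\sqrt{I_2}\,\zeta_2\sin\xi_2$. The phases $\xi_1$ and $\xi_2$ may be averaged independently, which gives
\begin{gather*}
\av{t^4}=[6,24],\qquad\av{t^2|D|^2}=[10,40],\qquad\av{|D|^4}=[150,456],\\
\Im\av{t^2D^2}=[8,32],\qquad\Im\av{D^2|D|^2}=[120,480],\\
\Im\av{D^2(St)^2}=[-8,\tfrac{352}{25}].
\end{gather*}
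Thus $\av{J_4}=[-\frac{27}{16},-\frac94]$ and $\av{t^2J_2}=[-\frac12,-2]$. Since $H_1=\frac32t$, Euler's identity gives $\av{H_1H_3}=6\av{J_4}$. Further,
\[
H_2=-\tfrac32(I_1-I_2)-\tfrac92(I_1\cos2\xi_1-I_2\cos2\xi_2),\qquad\av{H_2^2}=[\tfrac{99}8,-\tfrac92].
\]
Therefore
\[
w_4=13\av{J_4}+\av{H_2^2}+\tfrac94\av{t^2J_2}=[-\tfrac{171}{16},-\tfrac{153}4].
\]

The non-constant Fourier coefficients of $\psi=\frac18D^2+\frac14tSt$ are
\begin{gather*}
\hat\psi_{\pm2\zeta_1}=\tfrac{9-28i}{40}I_1,\qquad\hat\psi_{\pm2\zeta_2}=\tfrac{-9-28i}{40}I_2,\\
\hat\psi_{\pm(\zeta_1+\zeta_2)}=-\tfrac{33i}{20}\sqrt{I_1I_2},\qquad\hat\psi_{\pm(\zeta_1-\zeta_2)}=\tfrac{17i}{20}\sqrt{I_1I_2}.
\end{gather*}
Using also $\Im St=-\frac45t$, the four terms of $m_4$ contribute, in order,
\[
\Im m_4=[-\tfrac52,-10]+[\tfrac25,\tfrac85]+[-\tfrac14,\tfrac{11}{25}]+[\tfrac{1081}{1000},4]=[-\tfrac{1269}{1000},-\tfrac{99}{25}].
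\]
Hence
\begin{equation}\label{order4}
w_4-10\Im m_4=[\tfrac{801}{400},\tfrac{27}{20}].
\end{equation}

\begin{proof}[Proof of Proposition \ref{expansion}]
The coefficient of $\lambda-10$ follows from \eqref{envelope} and \eqref{m2}. So let $\lambda=10$ and $z_j=\sqrt{I_j}$. Give $z$ weight one and $\rho$ weight two. By \eqref{LS}, the quantities $t_0$, $t^\perp$ and $\nu$ have weight at least two. Up to terms of weight three,
\[
t=t^{(1)}+t_0+2Y_1\cos2\xi_1+2Y_2\cos2\xi_2+2Y_3\cos(\xi_1+\xi_2).
\]
Terms of weight three in $t$ do not affect $\Psi$ in weight four, because $t^{(1)}$ lies in the kernel of $Q_{10}$. The part of $\Psi$ of weight four is therefore the sum of \eqref{order4} and
\[
\tfrac12t_0^2-\tfrac{51}{10}t_0(I_1-I_2)+135(Y_1^2+Y_2^2)+96Y_3^2-\tfrac{1053}{10}(I_1Y_1-I_2Y_2).
\]
By \eqref{LS} this expression is stationary in the $Y_j$; the multiplier $\nu$ enters those equations only in higher weight. So $Y_1=\frac{39}{100}I_1$, $Y_2=-\frac{39}{100}I_2$ and $Y_3=0$, and these terms contribute $[-\frac{41067}{2000},0]$.

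The constraint $\Re m=\rho$ and \eqref{m2} give $t_0=-2\rho-\frac{21}{10}(I_1-I_2)$ in weight two. The terms containing $t_0$ thus contribute
\[
2\rho^2+\tfrac{72}5\rho(I_1-I_2)+\tfrac{2583}{200}(I_1-I_2)^2 .
\]
Here $2\rho^2$ is the quadratic term of $w_0(\rho)$. Finally,
\[
[\tfrac{801}{400},\tfrac{27}{20}]+[-\tfrac{41067}{2000},0]+[\tfrac{2583}{200},-\tfrac{2583}{100}]=[-\tfrac{702}{125},-\tfrac{612}{25}].\qedhere
\]
\end{proof}

\end{document}
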